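\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\J}{\mathcal{J}}
\renewcommand{\P}{\mathcal{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\renewcommand{\L}{\mathcal{L}}
\newcommand{\U}{\mathcal{U}}
\renewcommand{\S}{\mathcal{S}}
\newcommand{\slk}{\operatorname{sl}}
\newcommand{\link}{\operatorname{link}}
\newcommand{\cz}{\operatorname{CZ}}
\newcommand{\ee}{\mathbf{e}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title[Transverse foliations with prescribed binding]{Transverse foliations with prescribed binding for Reeb flows on the tight $3$-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

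\begin{document}

\begin{abstract}
Weakly convex contact forms on the tight $3$-sphere are those without Reeb orbits of Conley-Zehnder index below $2$. Assuming only that the index-$2$ orbits are hyperbolic, we show that a finite set of orbits of index $2$ or $3$ lies in the binding of a weakly convex foliation if and only if its elements are unknotted, have self-linking number $-1$ and are mutually unlinked. This removes the hypotheses on actions and on index-$3$ orbits from a theorem of de Paulo, Hryniewicz, Kim and Salom\~ao. More generally, for every contact form on the tight $3$-sphere, every unlink of Reeb orbits with self-linking numbers $-1$ lies in the compact binding of a finite energy foliation. If no degenerate simple orbit has self-linking number $-1$ and rotation number $1$, this binding is finite and carries a smooth genus zero transverse foliation. Examples show that the last hypothesis cannot be dropped.
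\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

This paper determines which Reeb orbits can be prescribed in the binding of a weakly convex foliation of the tight $3$-sphere. It also extends the existence of finite energy foliations to all contact forms on this sphere.

In Hamiltonian applications one wants a given orbit, typically a Lyapunov orbit, to be a binding orbit, and one cannot assume that the flow is nondegenerate. The known existence theorems pay for this with conditions on the actions and linking numbers of the other orbits. We show that on $S^3$ such conditions are not needed to place the given orbits in the binding.

\subsection{Transverse foliations and weakly convex Reeb flows}
Let $\lambda_0$ be the standard Liouville form on $\C^2$ and $\xi_0=\ker\lambda_0|_{S^3}$. Throughout, $\lambda=f\lambda_0$ with $f\colon S^3\to(0,\infty)$ smooth, $R$ is its Reeb vector field and $\phi_t$ its flow. We write $\cz(P)$, $\rho(P)$ and $\slk(P)$ for the Conley-Zehnder index, the rotation number and the self-linking number of a periodic orbit; see Section~\ref{sec:def}. The set of index-$j$ orbits is $\P_j(\lambda)$, and $\P_j^{u,-1}(\lambda)$ consists of those which are unknotted with self-linking number $-1$. Orbits are \emph{mutually unlinked} if their pairwise linking numbers vanish. The form $\lambda$ is \emph{weakly convex} if every orbit has index at least $2$.

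A {\bf transverse foliation} \cite{HS} consists of a finite set of simple periodic orbits, the \emph{binding}, and a smooth foliation of their complement by properly embedded surfaces transverse to $R$. Each leaf must be the interior of a compact immersed surface whose boundary consists of binding orbits. The flow orients the leaves. An end of a leaf, or \emph{puncture}, is positive if the boundary orientation there agrees with the flow, and negative otherwise. The foliation has \emph{genus zero} if all its leaves do. Since trajectories cross leaves positively,
\begin{equation}\label{eq:obs}
\text{every periodic orbit outside the binding links with some binding orbit.}
\end{equation}

\begin{thm}[Hofer-Wysocki-Zehnder \cite{fols}]\label{thm:HWZ}
The Reeb flow of a nondegenerate contact form on $(S^3,\xi_0)$ has a genus zero transverse foliation with binding orbits of index $1$, $2$ or $3$.
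\end{thm}

For weakly convex forms the foliation has the following shape.

\begin{dfn}\label{def:wc}
A {\bf weakly convex foliation} is a transverse foliation with $l\ge0$ binding orbits $P_{2,i}$ of index $2$, $l+1$ binding orbits $P_{3,j}$ of index $3$, and no others, whose leaves have simply covered ends and are as follows.
\begin{itemize}
\item[(i)] Each $P_{2,i}$ bounds two planes, which form with it a $C^1$-embedded sphere $\S_i$. Each component $\U_j$ of $S^3\setminus\bigcup_i\S_i$ contains exactly one orbit $P_{3,j}$.
\item[(ii)] If $\S_i\subset\partial\U_j$, there is one cylinder in $\U_j$ with a positive puncture at $P_{3,j}$ and a negative puncture at $P_{2,i}$.
\item[(iii)] If $\partial\U_j$ has $k_j\geq1$ components, the other leaves in $\U_j$ form $k_j$ families of planes asymptotic to $P_{3,j}$, parametrized by $(0,1)$. At each end, a family breaks into a cylinder from (ii) and a plane from (i).
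\item[(iv)] If $l=0$, the leaves are the pages of an open book, and they are disk-like global surfaces of section.
\end{itemize}
\end{dfn}

Unlike \cite{dPHKS}, we allow $l=0$. The following result is our starting point.

\begin{thm}[de Paulo-Hryniewicz-Kim-Salom\~ao \cite{dPHKS}]\label{thm:old}
Let $\lambda$ be weakly convex, and suppose that:
\begin{itemize}
\item[I.] $\P_2(\lambda)=\P_2^{u,-1}(\lambda)$ is finite and non-empty, and its elements are hyperbolic and mutually unlinked.
\item[II.] Every orbit which does not cover an element of $\P_2(\lambda)$ has larger action than all elements of $\P_2(\lambda)$.
\item[III.] No orbit in $\P_3^{u,-1}(\lambda)$ links with an orbit in $\P_2(\lambda)$.
\end{itemize}
Then there is a weakly convex foliation whose binding contains $\P_2(\lambda)$.
\end{thm}

Foliations near a saddle-center were constructed earlier in \cite{dPS}, and $3$-$2$-$1$ foliations with prescribed binding in \cite{Lemos}. The closest later result is the criterion of Liu and Salom\~ao \cite{LS1}, applied to celestial mechanics in \cite{LS1,LS2}. It prescribes the whole binding of one chamber in a lens space. It assumes that the holomorphic planes bounded by the index-$2$ orbits are given, and that there is no further orbit with rotation number $1$, unlinked with the interior binding orbit, below a certain action.

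\subsection{Main results}
Call a set of orbits \emph{admissible} if its elements are unknotted, have self-linking number $-1$ and are mutually unlinked.

\begin{thm}\label{main1}
Let $\lambda$ be a weakly convex contact form on $(S^3,\xi_0)$ whose index-$2$ orbits are hyperbolic. Let $\L$ be a finite, possibly empty, set of orbits of index $2$ or $3$.
\begin{itemize}
\item[(i)] $\L$ is contained in the binding of a weakly convex foliation if and only if it is admissible.
\item[(ii)] $\L$ is the binding of a weakly convex foliation if and only if it is maximal among admissible sets of orbits of index $2$ or $3$.
\end{itemize}
\end{thm}

There may be infinitely many index-$2$ orbits, and those outside $\L$ may be knotted or linked.

\begin{cor}\label{cor}
Theorem~\ref{thm:old} holds without hypotheses {\rm II} and {\rm III}. On the other hand, if $\lambda$ is weakly convex, has hyperbolic index-$2$ orbits and satisfies {\rm III}, then $\P_2(\lambda)$ is automatically finite and admissible.
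\end{cor}

Theorem~\ref{main1} follows from a statement without convexity. Call a simple orbit $P$ \emph{resonant} if it is degenerate, $\slk(P)=-1$ and $\rho(P)=1$. A \emph{standard unlink} is a finite, possibly empty, set of simple orbits which have self-linking number $-1$ and bound disjoint embedded disks.

\begin{thm}\label{main2}
Let $\lambda$ be a contact form on $(S^3,\xi_0)$ without resonant orbits, and let $\L$ be a standard unlink. Then there is a genus zero transverse foliation whose binding contains $\L$, with the following properties.
\begin{itemize}
\item[(i)] The binding orbits are mutually unlinked and have self-linking number $-1$. Every leaf has exactly one positive puncture.
\item[(ii)] If all orbits in $\L$ have index $1$, $2$ or $3$, then every binding orbit either has index $1$, $2$ or $3$, or is degenerate with rotation number $0$.
\end{itemize}
\end{thm}

This contains Theorem~\ref{thm:HWZ}. With no hypothesis at all on $\lambda$ there is still a foliation, but its binding may be infinite. Below, $\widetilde J$ is the $\R$-invariant almost complex structure on $\R\times S^3$ with $\widetilde J\partial_a=R$ and $\widetilde J|_{\xi_0}=J$.

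\begin{thm}\label{main3}
Let $\lambda$ be any contact form on $(S^3,\xi_0)$, let $J$ be any $d\lambda$-compatible complex structure on $\xi_0$, and let $\L$ be a standard unlink. Then $\R\times S^3$ has an $\R$-invariant partition into embedded $\widetilde J$-holomorphic punctured spheres, with one positive puncture each and uniformly bounded energy, such that:
\begin{itemize}
\item[(i)] The trivial cylinders in the partition fill $\R\times K$, where $K\neq S^3$ is a compact union of mutually unlinked periodic orbits. It contains $\L$ and all asymptotic limits.
\item[(ii)] The other curves project to the leaves of a continuous foliation of $S^3\setminus K$. These leaves are smooth, properly embedded and transverse to $R$.
\item[(iii)] If there is no resonant orbit, $K$ consists of finitely many orbits.
\end{itemize}
\end{thm}

The assumptions on degenerate orbits in Theorems~\ref{main1} and~\ref{main2} cannot be dropped, even for $\L=\emptyset$.

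\begin{prop}\label{prop:examples}
\begin{itemize}
\item[(i)] For every $k$ there is a weakly convex contact form on $(S^3,\xi_0)$ with no transverse foliation whose binding orbits all have index at most $k$.
\item[(ii)] There is a contact form on $(S^3,\xi_0)$ with no transverse foliation whose binding orbits are mutually unlinked.
\end{itemize}
\end{prop}

\begin{rem}
The smooth foliations of Theorems~\ref{main1} and~\ref{main2} have the same binding as a holomorphic one, but we do not claim that their own leaves lift to holomorphic curves. We do not decide whether every Reeb flow has a transverse foliation when linked binding orbits of arbitrary index are allowed.
\end{rem}

When $\P_2(\lambda)=\emptyset$, Theorem~\ref{main1} recovers the global surfaces of section of \cite{convex}, and those of Hryniewicz \cite{Hry} for index-$3$ orbits. Theorems~\ref{main1} and~\ref{main3} are analogues for Reeb flows of the transverse foliations of Le Calvez \cite{LeC}, whose singularities are maximal unlinked sets of fixed points. For surface maps, holomorphic foliations were built by Bramham \cite{Bram}, and Floer-theoretic ones by Connery-Grigg \cite{CG}. Obtaining a foliation by stretching the neck in a family of holomorphic spheres is the idea of \cite{fols}. Approximating a degenerate form while keeping given orbits comes from \cite{convex}, and is also used in \cite{Hry,dPHKS}. Averaging closed $1$-forms along a flow goes back to Schwartzman \cite{Schw} and Fried \cite{Fried}.

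\subsection{Sketch of the proofs}
For nondegenerate $\lambda$, we place $\L$ on disjoint holomorphic spheres of a ruling of $S^2\times S^2$ and stretch the neck. Of the limit curves we remember one property: their slices at equal heights are unlinked. This property survives all further limits. After translating the curves to infinity finitely many times, the cylinder over every asymptotic limit belongs to the family. Linking numbers then force the family to be $\R$-invariant, for every $J$ (Section~\ref{sec:neck}). A further limit handles degenerate forms. Without resonant orbits, the ends of the leaves converge exponentially and the binding is finite (Section~\ref{sec:regular}). Finally, we average finitely many leaves along the flow and obtain a circle-valued Morse-Bott function which increases along trajectories (Section~\ref{sec:smooth}). Its level sets form the smooth foliation. Separating its critical values replaces the gluing arguments of \cite{dPHKS}.

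\section{Basic definitions}\label{sec:def}

Fix a global trivialization of $\xi_0$, and let $\pi\colon TS^3\to\xi_0$ be the projection along $R$. The space $\J$ of $d\lambda$-compatible complex structures on $\xi_0$ does not depend on $f$. An orbit $P$ of period $T$, parametrized by $\R/\Z$, has the asymptotic operator
\[
A_P\eta=-J(\nabla_t\eta-T\nabla_\eta R),
\]
where $\nabla$ is a symmetric connection. Its eigenfunctions vanish nowhere. Their winding numbers increase weakly with the eigenvalue, and each integer is attained by two eigenvalues, counted with multiplicity \cite{props2}. The index $\cz(P)$ is the winding of the largest negative eigenvalue plus that of the smallest non-negative one. It is lower semi-continuous. The rotation number $\rho(P)$ is the average number of turns per period of the linearized flow on $\xi_0$. It is continuous, $\rho(P^m)=m\rho(P)$, and
\[
\cz\ge1\Leftrightarrow\rho>0,\qquad \cz\ge2\Rightarrow\rho\ge1,\qquad \cz\ge3\Leftrightarrow\rho>1,\qquad \cz\ge2\rho-1 .
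\]
For nondegenerate orbits, $\cz=\lfloor\rho\rfloor+\lceil\rho\rceil$. A non-zero element of $\ker A_P$ has winding $\rho(P)$.

The Seifert framing of a simple orbit $P$ winds $-\slk(P)$ times in the global trivialization. The rotation number in the Seifert framing is therefore
\[
\rho_S(P)=\rho(P)+\slk(P).
\]
Near $P$ we use coordinates $(\tau,z)\in\R/T\Z\times\C$ with $P=\{z=0\}$, such that along $P$ we have $R=\partial_\tau$ and $\xi_0=\ker d\tau$, and constant sections give the Seifert framing. We write $z=re^{2\pi i\vartheta}$. Winding numbers in these coordinates are called \emph{Seifert windings}.

\begin{lem}\label{lem:local}
Let $P$ be a simple orbit, and let $P_k\ne P$ be simple orbits converging to $P^m$, with $\link(P_k,P)=0$. Then $P$ is degenerate, $\rho_S(P)=0$ and $m=1$.
\end{lem}

\begin{proof}
Let $\psi$ be the local return map of $P$. Then $P_k$ corresponds to a point $x_k\neq0$ of least period $m$, with $x_k\to0$. A limit of $x_k/|x_k|$ is fixed by $D\psi(0)^m$, and the corresponding periodic solution of the linearized flow has Seifert winding $\link(P_k,P)=0$. Hence $\rho_S(P)=0$. So the eigenvalues of $D\psi(0)$ are positive, and they must equal $1$. Now
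\[
0=\psi^m(x_k)-x_k=\Big(\sum_{j<m}D\psi(0)^j+o(1)\Big)(\psi(x_k)-x_k),
\]
and the matrix is invertible. Thus $\psi(x_k)=x_k$.
\end{proof}

Put $\sigma(P)=\slk(P)+1$, and extend $\sigma$ linearly to formal sums of simple orbits.

\begin{lem}\label{lem:euler}
Let $S$ be a connected surface of genus $g$, transverse to $R$, with $p$ positive and $m$ negative ends. Suppose that the ends approach simple orbits along their Seifert framings. Then $p\ge1$ and $\sigma(\partial S)=2(g+p-1)\ge0$.
\end{lem}

\begin{proof}
Stokes' theorem for $d\lambda$ gives $p\ge1$. The map $\pi\colon TS\to\xi_0$ is an isomorphism, so $TS$ is trivialized. At an end asymptotic to $P$, the normal vector to the boundary winds $-\slk(P)$ times in the direction of the flow. By the Poincar\'e-Hopf theorem, $2-2g-p-m=-\slk(\partial S)$. Finally, $\sigma(\partial S)=\slk(\partial S)+p-m$.
\end{proof}

\subsection{Pseudo-holomorphic curves}
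By a \emph{curve} we mean a non-constant $\widetilde J$-holomorphic map $\tilde u=(a,u)\colon\C\setminus\Gamma\to\R\times S^3$ of finite Hofer energy, such that $\infty$ is a positive puncture and the finite set $\Gamma$ consists of negative punctures. Its translate by $c\in\R$ is $\tilde u_c=(a+c,u)$. At the punctures we use the coordinates $w=e^{2\pi(s+it)}$ with $s\to+\infty$, or $w-w_0=e^{2\pi(s+it)}$ with $s\to-\infty$. We need the following facts.

\begin{itemize}
\item[(F1)] On each end, for every sequence $|s_k|\to\infty$, a subsequence of suitable translates of $\tilde u(s_k+s,t)$ converges in $C^\infty_{\rm loc}$ to the cylinder over a periodic orbit, an \emph{asymptotic limit} \cite{Hofer}. Its period $T$ depends only on the end. In particular $\partial_sa\to T$, and curves are proper. The energy is the period at $\infty$.
\item[(F2)] Either the zeros of $\pi\circ du$ are isolated and have positive degree, or $\pi\circ du\equiv0$ and the image is a trivial cylinder $\R\times P$ \cite{props2}. In the second case we call the curve \emph{trivial}.
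\item[(F3)] Two curves with different images have isolated intersections. These count positively and persist under small perturbations. Outside a discrete set, the image of a curve is a smooth surface \cite[Appendix E]{MS}.
\item[(F4)] If $\lambda$ is nondegenerate, each end of a non-trivial curve has a single asymptotic limit $P^m$, with $P$ simple. The functions $a-Ts$ and $\tau-Tt$ converge to constants, and
\begin{equation}\label{eq:asymp}
z(s,t)=e^{\mu s}(\ee(t)+o(1)),
\end{equation}
where the error tends to $0$ with its derivatives, $\mu s<0$, and $\ee$ is an eigenfunction of $A_{P^m}$ with eigenvalue $\mu$ \cite{props1}. Every curve covers a somewhere injective one \cite{props2}.
\end{itemize}

Let $(\lambda_n,J_n)\to(\lambda,J)$ in $C^\infty$, and let $\tilde u_n$ be curves for $(\lambda_n,J_n)$. A curve $\tilde u\colon\C\setminus\Gamma\to\R\times S^3$ is a \emph{limit} of the $\tilde u_n$ if, after affine reparametrizations, a subsequence converges to it in $C^\infty_{\rm loc}(\C\setminus\Gamma)$. The next lemma is the usual bubbling-off analysis.

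\begin{lem}\label{lem:compact}
Suppose that the $\tilde u_n$ have energy at most $C$ and that $\tilde u_n(0)\to p$. Then they have a limit $\tilde u$ of energy at most $C$, obtained by reparametrizations fixing $0$, with $\tilde u(0)=p$.
\end{lem}

\begin{proof}
Let $T_0>0$ be smaller than all periods of all the forms. Each $\tilde u_n$ has at most $C/T_0$ negative punctures. Fix a closed ball $B$ about $p$. Rescale so that the unit disk is the largest disk about $0$ mapped into $B$. Then some point of the unit circle is mapped to $\partial B$.

At a point where the gradients blow up, and which is not a limit of punctures, a finite energy plane bubbles off and absorbs $d\lambda_n$-area at least $T_0$ \cite{Hofer}. This cannot happen in the open unit disk, since planes are proper. After passing to a subsequence, the bubbling points and the limits of punctures form a finite set $\Gamma\not\ni0$, and $\tilde u_n\to\tilde u$ in $C^\infty_{\rm loc}(\C\setminus\Gamma)$. By Stokes' theorem, the integral of $u^*\lambda$ over small counterclockwise circles about points of $\Gamma$ is at least $T_0$. So these points are negative punctures. If $\Gamma=\emptyset$, then $\tilde u$ meets $\partial B$. In both cases $\tilde u$ is non-constant, and $\infty$ is a positive puncture by Stokes' theorem.
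\end{proof}

\subsection{Unlinked systems and finite energy foliations}
A \emph{level circle} of $\tilde u$ at height $c$ is a component of $a^{-1}(c)$ without critical points of $a$. We regard it as a loop in $S^3$, oriented so that $\lambda$ is positive on it. Two curves, possibly equal, are \emph{unlinked} if the following holds: whenever a level circle of the first and a level circle of the second have the same height and disjoint images, their linking number is zero.

Level circles persist under perturbation, so this relation passes to limits along a common subsequence. It depends only on the images of the curves. Indeed, it suffices to test it at almost every height, and there the level circles cover the components of a smooth link, by (F3).

For generic $c_1<c_2$, the intersection number in $[c_1,c_2]\times S^3$ of two curves with different images is the difference between the linking numbers of their slices at heights $c_2$ and $c_1$. By (F3),
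\begin{equation}\label{eq:disjoint}
\text{unlinked curves have equal or disjoint images.}
\end{equation}

A \emph{system} is a set of pairwise unlinked curves, with uniformly bounded energy, whose images cover $\R\times S^3$.

\begin{lem}\label{lem:system}
Let $\G_n$ be systems for $(\lambda_n,J_n)\to(\lambda,J)$ with a common energy bound. After passing to a subsequence, the set of all limits of curves $\tilde u_n\in\G_n$ is a system with the same energy bound.
\end{lem}

\begin{proof}
The limits cover $\R\times S^3$ by Lemma~\ref{lem:compact}. Take a dense sequence of points $p_k$. By a diagonal argument, we may assume that for each $k$ the curves of $\G_n$ through $p_k$ converge, along the whole sequence, to a curve $\tilde v^k$ through $p_k$. Let $\G'$ be the set of limits of the curves $\tilde v^k$. It covers $\R\times S^3$. Any limit $\tilde u$ of curves in $\G_n$ is unlinked with every $\tilde v^k$, and hence with every curve in $\G'$. By \eqref{eq:disjoint}, $\tilde u$ has the same image as a curve in $\G'$. Thus any two such limits are unlinked.
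\end{proof}

\begin{dfn}
A \emph{finite energy foliation} is a translation invariant system $\tilde\F$ of embedded curves such that $\pi\circ du$ vanishes nowhere for each non-trivial $\tilde u\in\tilde\F$. Its \emph{binding} $K\subset S^3$ is the union of the projections of its trivial curves. The projections of the other curves are its \emph{regular leaves}. We write $\tilde\F_n\to\tilde\F$ if the energies are uniformly bounded and every limit of curves in $\tilde\F_n$ has the same image as a curve in $\tilde\F$.
\end{dfn}

By \eqref{eq:disjoint}, the constant sequence $\tilde\F$ converges to $\tilde\F$. Also, the image of a non-trivial curve is not invariant under any non-zero translation, because its $d\lambda$-area is positive and finite.

\begin{lem}\label{lem:fef}
Every finite energy foliation $\tilde\F$ has properties {\rm (i)} and {\rm (ii)} of Theorem~\ref{main3}, apart from the statement about $\L$. Moreover, if $\tilde\F_n\to\tilde\F$ with energy bound $C$, then:
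\begin{itemize}
\item[(a)] If $x_n\to x\notin K$, then for large $n$ the point $x_n$ lies on a regular leaf of $\tilde\F_n$. Near $x_n$ these leaves converge smoothly to the leaf through $x$.
\item[(b)] If the closures of regular leaves $F_n$ of $\tilde\F_n$ converge to $Z$ in the Hausdorff sense, then the regular leaves of $\tilde\F$ meeting $Z$ have total $d\lambda$-area at most $C$.
\end{itemize}
\end{lem}

\begin{proof}
Limits of trivial curves are trivial, so $K$ is compact. By (F1), the cylinder over an asymptotic limit is a limit of translates of a curve, so asymptotic limits lie in $K$. A non-trivial curve is disjoint from its translates. Hence it projects to a properly embedded surface in $S^3\setminus K$, transverse to $R$, and two such surfaces are equal or disjoint.

For (a), apply Lemma~\ref{lem:compact} to the curves through $(0,x_n)$. The limit covers the non-trivial curve through $(0,x)$. By (F2) it has no zero of $\pi\circ du$, since the approximating curves have none. This proves (a). For the constant sequence, (a) shows that in a small flow box the regular leaves are disjoint graphs depending continuously on the point. So they form a continuous foliation.

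For (b), take finitely many distinct leaves meeting $Z$. Along a subsequence, each is the projection of a limit of translates of the curve over $F_n$. Compact pieces of these leaves are disjoint, so they are approximated by disjoint parts of $F_n$. The area of $F_n$ is at most $C$.

Suppose finally that $K=S^3$, and fix an orbit $P$. Let $\beta$ be a closed $1$-form on $S^3\setminus P$, equal to $d\vartheta$ near $P$, whose periods are the linking numbers with $P$. The function $\beta(R)$ is bounded, and has zero mean on every other orbit. As the flow preserves volume, $\int\beta\wedge d\lambda=\int\beta(R)\,\lambda\wedge d\lambda=0$. But by Stokes' theorem this integral is the period of $P$, up to sign. Hence $K\ne S^3$.
\end{proof}

\section{Stretching the neck}\label{sec:neck}

Birman and Wrinkle \cite{BW} proved that the unlink is transversely simple. In particular, two transverse unlinks with the same number of components, all of self-linking number $-1$, are transversely isotopic. Transverse isotopies extend to contact isotopies. So, after applying a contactomorphism, we may and do assume that $\L$ consists of the circles
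\begin{equation}\label{eq:L}
L_j=\{(e^{i\varphi},\zeta_j)/\sqrt2:\varphi\in\R\}\subset S^3,
\end{equation}
for distinct complex numbers $\zeta_j$ of modulus $1$.

For nondegenerate $\lambda$, there is a residual set $\J_{\rm reg}(\lambda)\subset\J$ such that every somewhere injective non-trivial curve, with positive limit $P_+$ and negative limits $P_1,\dots,P_k$, satisfies
\begin{equation}\label{eq:index}
\cz(P_+)-1-\sum_{j=1}^k(\cz(P_j)-1)\ge1;
\end{equation}
see \cite{Drag}. Call an orbit \emph{low} if its index is $1$, $2$ or $3$.

\begin{prop}\label{prop:nondeg}
Let $\lambda=f\lambda_0$ be nondegenerate, with the circles \eqref{eq:L} among its orbits, and let $J\in\J$. There is a finite energy foliation whose binding contains $\L$, with an energy bound $C$ depending only on an upper bound for $f$. If $J\in\J_{\rm reg}(\lambda)$ and the orbits in $\L$ are low, then the binding orbits can be taken to be low.
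\end{prop}

We prove this in the next three subsections.

\subsection{A first system}
The map $(a,x)\mapsto\sqrt{e^af(x)}\,x$ identifies $\R\times S^3$ with $\C^2\setminus\{0\}$, and $e^a\lambda$ with $\lambda_0$. Choose $0<r_0<r_1$ such that the collar $[-1,1]\times S^3$ lies in the open shell between the spheres of radii $\sqrt2r_0$ and $\sqrt2r_1$. Compactify the bidisk $\{|z_1|,|z_2|<2r_1\}$ to $X=S^2\times S^2$, with factors of equal area, by adding $D_1=\{\infty\}\times S^2$ and $D_2=S^2\times\{\infty\}$.

Take a smooth non-decreasing function $g\colon[0,2r_1]\to(0,2r_1)$ which is constant near the endpoints and satisfies $g(r)=r$ on $[r_0,r_1]$. The closures
\[
\Sigma_j=\overline{\{(z_1,\zeta_j\,g(|z_1|))\}}\subset X
\]
are disjoint spheres in the class of $D_2$. They are symplectic, since their second component has rank at most one. Each $\Sigma_j$ meets the collar in $[-1,1]\times L_j$. We can therefore choose a compatible almost complex structure on $X$ which equals $\widetilde J$ near the collar and makes $D_1$, $D_2$ and all $\Sigma_j$ holomorphic.

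Replace the collar by $[-n,n]\times S^3$, equipped with $\widetilde J$. Identifying $[-n,n]$ with $[-1,1]$ gives a compatible almost complex structure on $X$. By Gromov's theorem \cite{Gromov}, \cite[Section 9.4]{MS}, $X$ is foliated by the embedded holomorphic spheres in the class of $D_2$. The stretched $\Sigma_j$ are among them. Each sphere other than $D_2$ misses $D_2$ and meets $D_1$ once.

\begin{lem}\label{lem:spheres}
Disjoint level circles of these spheres at the same height in the neck have linking number zero. Their $\lambda$-integrals are at most $C=4\pi e\,r_1^2$.
\end{lem}

\begin{proof}
We may assume that the height $c$ is a regular value. The symplectic form has the primitive $\lambda_0$ on the bidisk, and on the neck this is a multiple of $\lambda$ by a function of the height with values in $[e^{-1},e]$. A component of the part of a sphere above height $c$ must meet $D_1$, since otherwise its area would be negative by Stokes' theorem. So this part is connected, and the components of the part below height $c$ are disks. Thus disjoint level circles bound disjoint disks in the $4$-ball bounded by $\{c\}\times S^3$, and have linking number zero. The disks have area at most $4\pi r_1^2$, which gives the bound.
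\end{proof}

Fix $p\in\R\times S^3$. For large $n$ it lies in the neck. By SFT compactness \cite{BEHWZ,CM}, the spheres through $p$, with a marked point at $p$, converge along a subsequence to a genus zero building. Its levels lie in the completed lower part $X_-$, in copies of $\R\times S^3$, and in the completed upper part $X_+$.

By Stokes' theorem, each non-constant component in $X_+$ meets $D_1\cup D_2$. Intersection numbers with $D_1$ and $D_2$ are non-negative, and add up to $1$ and $0$ respectively. So there is exactly one non-constant component in $X_+$, and it is somewhere injective. Every other non-constant component has a positive puncture, and following positive punctures upwards leads to the component in $X_+$. Since the building has genus zero, each of them has exactly one positive puncture.

In particular, the spheres through $p$ have a limit which is a curve through $p$, of energy at most $C$. The proof of Lemma~\ref{lem:system} uses only this and Lemma~\ref{lem:spheres}. So along a subsequence the limits of the spheres form a system $\G$. It contains the trivial cylinders over $\L$.

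\subsection{Translation invariance}
Let $K(\G)$ be the set of simple orbits $P$ such that $\R\times P$ is the image of a curve in $\G$. Suppose that a curve in $\G$ has an asymptotic limit covering an orbit $P\notin K(\G)$. Apply Lemma~\ref{lem:system} to translates of $\G$ which follow this end. We obtain a system $\G'$ with $K(\G')\supset K(\G)\cup\{P\}$. Only finitely many orbits have period at most $C$. So after finitely many such replacements, we may assume that
\[
\text{all asymptotic limits of curves in $\G$ cover orbits in $K(\G)$.}
\]

Consider an end of a non-trivial curve in $\G$, asymptotic to $P^m$. By \eqref{eq:asymp} its distant level circles avoid $P$, so they have linking number zero with $P$. Hence $\ee$ has Seifert winding zero. The two independent eigenfunctions of $A_P$ with Seifert winding zero pull back to $P^m$, and account for all eigenfunctions of $A_{P^m}$ with this winding. Thus the level circle at height $h$ has the form
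\begin{equation}\label{eq:slice}
z=e^{\nu h}(\ee(\tau)+o(1)),\qquad |h|\to\infty,
\end{equation}
where now $\ee$ is an eigenfunction on $P$ with Seifert winding zero, and $\nu\ne0$ is its eigenvalue divided by the period of $P$. Translating the curve by $c$ multiplies $\ee$ by $e^{-\nu c}$.

\begin{lem}\label{lem:translate}
For $\tilde u,\tilde v\in\G$ and $c\in\R$, the curves $\tilde u$ and $\tilde v_c$ have equal or disjoint images.
\end{lem}

\begin{proof}
This is clear if one of the curves is trivial. Otherwise, suppose that the images differ and meet. Then they also meet for all nearby $c$. So we may assume that no end of $\tilde u$ has the same data $(P,\nu,\ee)$ in \eqref{eq:slice} as an end of $\tilde v_c$.

Take an end of each curve, of the same sign, and compare their level circles at a height $h$ with $|h|$ large. If the ends approach different orbits of $K(\G)$, the circles have linking number zero, because these orbits do. Suppose that they approach the same orbit, with data $(\nu,\ee)$ and $(\nu',\ee')$. The section $e^{\nu h}\ee-e^{\nu'h}\ee'$ vanishes nowhere and has Seifert winding zero. If $\nu\neq\nu'$, this holds because one term dominates. If $\nu=\nu'$, it holds because $\ee-\ee'$ is an eigenfunction with the same eigenvalue. In either case this section dominates the error terms in \eqref{eq:slice}. So the two circles are disjoint and have linking number zero.

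The intersection number of $\tilde u$ and $\tilde v_c$ in $[-h,h]\times S^3$ therefore vanishes for all large $h$. This contradicts (F3).
\end{proof}

Since $\G$ covers $\R\times S^3$, every translate of a curve in $\G$ has the same image as a curve in $\G$. Let $\tilde\F$ consist of the somewhere injective curves with these images. It is a translation invariant system, and each non-trivial member is disjoint from its non-zero translates. By Siefring \cite[Theorem 5.20]{Si2}, for nondegenerate $\lambda$, a somewhere injective non-trivial curve with this property is embedded, and its projection is an embedding transverse to $R$. Hence $\tilde\F$ is a finite energy foliation with binding $K(\G)\supset\L$.

\subsection{Indices}
Now let $J\in\J_{\rm reg}(\lambda)$, and let the orbits in $\L$ be low. The following count is as in \cite{fols}.

\begin{lem}\label{lem:low}
Suppose that the negative limits of a curve have index at least $1$. Then so does its positive limit $P_+$. If moreover $\cz(P_+)\le3$, then all its limits are low.
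\end{lem}

\begin{proof}
Recall that an orbit has index at least $1$ if and only if its rotation number is positive. For trivial curves the lemma follows at once. Otherwise apply \eqref{eq:index} to the underlying somewhere injective curve. Its negative limits have index at least $1$, so its positive limit has index at least $2$. Thus $\rho(P_+)\ge d$, where $d$ is the covering degree. If $\cz(P_+)\le3$, then $\rho(P_+)<2$ by nondegeneracy, so $d=1$. Now \eqref{eq:index} bounds the indices of the negative limits by $2$.
\end{proof}

Choose the almost complex structure on $X$ generically in the complement of the collar, the $\Sigma_j$, $D_1$ and $D_2$. Then somewhere injective curves in $X_\pm$ which pass through this open set have non-negative Fredholm index \cite{Drag}, \cite[Lecture 7]{Wendl}. The index is $\cz(P)-1$ for a plane in $X_-$ asymptotic to $P$. For the component of a building in $X_+$, with negative limits $P_1,\dots,P_k$, it is $2-\sum_j(\cz(P_j)-1)$. The curves of these types which miss the open set are the halves of the $\Sigma_j$ and planes inside the cylindrical end of $X_-$. The same inequalities hold for them, because $\L$ is low and by \eqref{eq:index}.

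So in a limit building, every plane in $X_-$ covers a plane whose limit has positive rotation number. Going upwards, Lemma~\ref{lem:low} shows that all orbits in the building have index at least $1$. The limits of the component in $X_+$ then have index at most $3$. Going downwards, all orbits in the building are low.

Thus all curves in the first system have low asymptotic limits. This property passes to limits of curves. Indeed, such a limit is a component of an SFT building in the symplectization whose top and bottom orbits are low, and Lemma~\ref{lem:low} applies in the same way. Finally, if $P^m$ is low then so is $P$. This completes the proof of Proposition~\ref{prop:nondeg}.

\section{Regular foliations}\label{sec:regular}

We now allow $\lambda$ to be degenerate.

\begin{dfn}
A finite energy foliation is \emph{regular} if:
\begin{itemize}
\item[(R1)] The binding is finite, and each binding orbit is an asymptotic limit of a regular leaf.
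\item[(R2)] Binding orbits with $\rho_S=0$ are hyperbolic.
\item[(R3)] Each end of a regular leaf converges to a simple orbit as in {\rm (F4)}, and $\ee$ has Seifert winding zero.
\end{itemize}
\end{dfn}

We say that a non-trivial curve has \emph{winding one} if $\pi(\partial u/\partial\operatorname{Re}w)$, read in the global trivialization, is a null-homotopic map $\C\setminus\Gamma\to\C\setminus\{0\}$. If $\pi\circ du$ has no zeros, this means that $\eta=\pi\,\partial_su$ winds once around each puncture.

\begin{prop}\label{prop:regular}
A finite energy foliation is regular in each of the following cases:
\begin{itemize}
\item[(a)] $\lambda$ is nondegenerate.
\item[(b)] $\lambda$ has no resonant orbits, and all non-trivial curves of the foliation have winding one.
\end{itemize}
\end{prop}

The proof rests on a dichotomy for ends. We state it for positive ends; negative ends are symmetric.

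\begin{lem}\label{lem:decay}
Consider a positive end of a curve. Let $\zeta=\eta$, or, if the end converges to a simple orbit as a set, let $\zeta$ be the coordinate $z$. Then one of the following holds.
\begin{itemize}
\item[(i)] $\zeta$ and its derivatives decay exponentially.
\item[(ii)] For some $s_k\to\infty$, positive multiples of $\zeta(s_k,\cdot)$ converge to a non-zero element of $\ker A_Q$, where $Q$ is an asymptotic limit.
\end{itemize}
If $\eta\not\equiv0$ decays exponentially, then the end behaves as in {\rm (F4)}.
\end{lem}

\begin{proof}
We have $u_s=\eta-a_tR$ and $u_t=J\eta+a_sR$. The identity $\nabla_su_t=\nabla_tu_s$ gives
\[
\pi\big(\nabla_s(J\eta)-\nabla_t\eta+a_s\nabla_\eta R+a_t\nabla_{J\eta}R\big)=0 .
\]
Near a simple orbit, write $dz(R)=Y(\tau,z)z$, and let $J'$ be the push-forward of $J$ by $dz|_{\xi_0}$. Then
\[
z_s+J'z_t+(a_t-a_sJ')Yz=0 .
\]
Both are linear Cauchy-Riemann equations. By (F1), along any sequence $s_k\to\infty$ a subsequence of their coefficients converges to those of $\partial_s\zeta=A_Q\zeta$, for an asymptotic limit $Q$.

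The function $n(s)=\max_t|\zeta(s,t)|$ is bounded. Suppose that for some $\ell$ and all large $s$ we have $n(s)\le\frac12\max_{|s'-s|\le\ell}n(s')$. Then $\sup_{s'\ge s+\ell}n\le\frac12\sup_{s'\ge s}n$, and (i) follows from elliptic estimates. Otherwise there are $s_k\ge2k$ with $n(s)<2n(s_k)$ for $|s-s_k|\le k$. A subsequence of $\zeta(s_k+s,t)/n(s_k)$ converges to a bounded non-zero solution of $\partial_s\zeta=A_Q\zeta$ on $\R\times\R/\Z$. Expanding in eigenfunctions shows that this solution is a constant element of $\ker A_Q$. This is (ii).

Suppose now that $\eta$ decays exponentially. Since $\Delta a=|\eta|^2$ and $\nabla a$ is bounded, Fourier series show that $a_s-T$ and $a_t$ decay exponentially. So does $u_s$, and $u(s,\cdot)$ converges exponentially to a periodic orbit. Then $z$ decays exponentially, and solves an equation whose coefficients converge exponentially, with all derivatives, to those of $\partial_s-A_Q$. Such a solution is zero or has the form \eqref{eq:asymp}, by \cite[Theorem A.1]{Si1}. A kernel of $A_Q$ is harmless here: multiplying $z$ by $e^{\delta s}$, with $\delta>0$ small, shifts the operator by $\delta$. Finally $z\not\equiv0$, since $\eta\not\equiv0$.
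\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:regular}]
The binding orbits are mutually unlinked and have bounded periods. By Lemma~\ref{lem:local}, a binding orbit is isolated in $K$ unless it is degenerate with $\rho_S=0$.

\emph{Step 1: all ends behave as in {\rm (F4)}.} In case (a) there is nothing to prove. In case (b), suppose that $\eta$ does not decay exponentially on some end. By Lemma~\ref{lem:decay}, some asymptotic limit $P^m$, with $P$ simple, has a kernel element of winding $1$. So $m\rho(P)=1$. If $\rho_S(P)=0$, then $\rho(P)$ is an integer, $m=1$, and $P$ is resonant. Hence $\rho_S(P)\ne0$, and $P$ is isolated in $K$.

The accumulation set of the end is a connected subset of $K$, so it equals $P$. The coordinate $z$ vanishes nowhere on the end. It has Seifert winding zero, because the curve is unlinked with $\R\times P$. Alternative (ii) of Lemma~\ref{lem:decay} for $z$ would give $\rho_S(P)=0$. So $z$ decays exponentially, and then so does $\eta$. This is a contradiction.

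\emph{Step 2: {\rm (R3)} holds.} Let an end be asymptotic to $P^m$. Since the curve is unlinked with $\R\times P$, the eigenfunction $\ee$ has Seifert winding zero. By \eqref{eq:asymp}, the end meets a small torus $\{r=\varepsilon\}$ transversely, in an embedded circle homologous to $m$ Seifert longitudes. Hence $m=1$. In case (b), $\eta=e^{\mu s}(\mu\ee+o(1))$ has winding $1$, so also $\slk(P)=-1$.

\emph{Step 3: the set $K'$ of asymptotic limits of regular leaves is finite, and its orbits satisfy {\rm (R2)}.} This is clear in case (a). In case (b), an orbit in $K'$ which is degenerate with $\rho_S=0$ would be resonant, by Step 2. If $K'$ were infinite, distinct orbits in $K'$ would converge to a cover $P^m$ of a binding orbit. By Lemma~\ref{lem:local}, $m=1$, so $\slk(P)=-1$, and $P$ would be resonant. In particular, the orbits of $K'$ are isolated in $K$.

\emph{Step 4: $K=K'$.} By Step 3 and Stokes' theorem, the areas of the regular leaves take finitely many positive values. So a set $Z$ as in Lemma~\ref{lem:fef}(b) meets only finitely many regular leaves. Suppose that the compact set $K''=K\setminus K'$ is non-empty. As $K\neq S^3$, there are points $x_n\notin K$ converging to a point of $K''$. Let $Z$ be a Hausdorff limit of the closures of the leaves through $x_n$. It is connected, and meets both $K''$ and $K'$. But it lies in the disjoint union of two compact sets, namely $K''$ and the union of $K'$ with finitely many regular leaves. This is a contradiction.
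\end{proof}

\section{Smoothing}\label{sec:smooth}

Let $\tilde\F$ be a regular finite energy foliation. Split its binding as $K=K_0\cup K_*$, according to whether $\rho_S$ is zero or not. Let $M$ be the compact manifold obtained by blowing up the orbits of $K_*$, that is, by adding the tori $\{r=0\}$ in the coordinates $(\tau,r,\vartheta)$. The flow extends smoothly to $M$. On $\partial M$ it is the action of the linearized flow on rays. In particular, it maps meridians to meridians, preserving their orientation.

Choose disjoint closed tubular neighborhoods $N_P$ of the binding orbits as follows.

If $P\in K_*$, trajectories on the boundary torus turn at a non-zero average rate, with the sign of $\rho_S(P)$. So for thin $N_P$ there are $b,c>0$ such that
\begin{equation}\label{eq:twist}
\operatorname{sign}(\rho_S(P))\,\Delta\vartheta\ge ct-b
\end{equation}
along every orbit segment of length $t$ in $N_P\setminus P$.

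If $P\in K_0$, then $P$ is hyperbolic with positive eigenvalues. Choose coordinates $(\tau,x,y)$, still in the Seifert framing, in which the linearized flow is $\dot x=-\kappa x$, $\dot y=\kappa y$, with $\kappa>0$. Put $q_P=y^2-x^2$. Then $dq_P(R)=2\kappa(x^2+y^2)+O(r^3)$, which is positive on $N_P\setminus P$ for thin $N_P$. The set $\{q_P=0\}\setminus P$ consists of four half-sheets. Two opposite ones are positive ends, and the other two are negative ends.

\begin{prop}\label{prop:smooth}
Every binding orbit of $\tilde\F$ has self-linking number $-1$. There is a smooth function $\theta\colon M\to\R/\Z$ such that:
\begin{itemize}
\item[(i)] $d\theta(R)>0$ on $M\setminus K_0$.
\item[(ii)] On the torus over $P\in K_*$, the derivative $\partial_\vartheta\theta$ has the sign of $\rho_S(P)$, and the level curves are Seifert longitudes.
\item[(iii)] Near each $P\in K_0$ we have $\theta=c_P+\varepsilon_Pq_P$ with $\varepsilon_P>0$, and the values $c_P$ are distinct.
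\end{itemize}
The components of the level sets of $\theta$ in $S^3\setminus K$ form a genus zero transverse foliation with binding $K$. Each leaf has exactly one positive puncture.
\end{prop}

\begin{lem}\label{lem:ends}
\begin{itemize}
\item[(a)] Only finitely many regular leaves have an end on $K_0$.
\item[(b)] Each end at $P\in K_*$ is a graph $\vartheta=g(\tau,r)$, with $g$ real-valued and bounded. The flow crosses it in the direction of $\rho_S(P)\,\partial_\vartheta$.
\item[(c)] Infinitely many regular leaves have an end at a given $P\in K_*$.
\end{itemize}
\end{lem}

\begin{proof}
(a) For $P\in K_0$, the eigenvalues of $A_P$ with Seifert winding zero are simple, one negative and one positive. Suppose that two ends of the same sign have eigenfunctions which are positive multiples of each other. After a translation, their leading terms in \eqref{eq:slice} agree. By Siefring's relative asymptotic formula \cite[Theorem 2.2]{Si1}, the difference of two ends at a nondegenerate orbit either vanishes or has the form \eqref{eq:asymp}. In the second case its eigenvalue is further from $0$, so its Seifert winding is non-zero, and the level circles are linked. This is impossible. So there are at most four ends at $P$.

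(b) The first claim follows from (R3). By \eqref{eq:twist}, trajectories near $P$ cross the graph with non-zero algebraic count in the stated direction. All crossings have the same direction, by transversality.

(c) Let $E$ be an end at $P$, given by (R1). Take an orbit segment in $N_P$ from $E$ to $E$. Close it up by a path in $E$, to a loop which is null-homologous in $N_P$. This is possible since $E$ contains a longitude. Any other leaf meeting the segment has positive intersection number with the loop, so it has an end at $P$. Infinitely many leaves meet the segment, because each of them does so in a finite set.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:smooth}]
\emph{Step 1: a closed form.} Let $\chi_0\ge0$ be a smooth function on $\R$, of integral $1$, which is positive exactly on $(-1,1)$. For a regular leaf $F$, the map $F\times\R\to S^3\setminus K$, $(x,t)\mapsto\phi_t(x)$, is a local diffeomorphism, and it is proper on $F\times[-1,1]$. Let $\beta_F$ be the push-forward of $\chi_0(t)\,dt$. It is a smooth closed $1$-form, and its integral over a path $\gamma$ is the average
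\[
\int_\gamma\beta_F=\int\chi_0(t)\,\big(\gamma\cdot\phi_t(F)\big)\,dt
\]
of intersection numbers. Its periods are the linking numbers with $\partial F$. Moreover $\beta_F(R)\ge0$, with strict inequality on $\phi_{(-1,1)}(F)$. If $F$ has no end on $K_0$, then $\beta_F$ vanishes near $K_0$.

By Lemma~\ref{lem:ends}(a), each point of $S^3\setminus K$ lies in $\phi_{(-1,1)}(F)$ for some $F$ with no end on $K_0$. By compactness and Lemma~\ref{lem:ends}(c), we can choose finitely many such leaves $F_k$ so that each $P\in K_*$ is a limit of one of them, and so that $\beta=\sum_k\beta_{F_k}$ satisfies $\beta(R)>0$ outside the interiors of the $N_P$.

By Lemma~\ref{lem:ends}(b), a path close to $P\in K_*$ has intersection number $\operatorname{sign}(\rho_S(P))\Delta\vartheta+O(1)$ with each end at $P$. Flowing for time at most $1$ changes $\vartheta$ by a bounded amount. Hence
\[
\beta=n_P\,d\vartheta+dh_P\quad\text{on }N_P\setminus P,\qquad n_P\,\rho_S(P)>0,\qquad h_P\text{ bounded}.
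\]

\emph{Step 2: extension to $M$.} Choose $t_1$ with $|n_P|(ct_1-b)>2\sup|h_P|$ for all $P\in K_*$. Let $\chi_P$ be a cut-off function, equal to $1$ near $P$, whose support is so thin that orbit segments of length $t_1$ meeting it stay in $N_P$. Then
\[
\beta'=\beta-\sum_{P\in K_*}d(\chi_Ph_P)
\]
equals $n_P\,d\vartheta$ near $P$, and so extends smoothly to $M$.

Consider an orbit segment of length $t_1$. If it lies in $N_P$ for some $P\in K_*$, the integral of $\beta'$ over it is positive, by \eqref{eq:twist}. Otherwise this integral equals that of $\beta$. It is then non-negative, and it is positive unless the segment lies in the interior of $N_P$ for some $P\in K_0$. So the closed form
\[
\beta''=\frac1{t_1}\int_0^{t_1}\phi_t^*\beta'\,dt
\]
satisfies $\beta''(R)\ge0$ on $M$, with strict inequality outside the interiors of the $N_P$, $P\in K_0$. It vanishes near $K_0$. On the meridians of $\partial M$ it has the sign of $n_P$.

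For $P\in K_0$, extend $q_P$ from $N_P$ to a function supported in a slightly larger neighborhood. For small $\varepsilon>0$, the form $\beta''+\varepsilon\sum_{P\in K_0}dq_P$ is positive on $R$ throughout $M\setminus K_0$.

\emph{Step 3: circle-valued functions.} Identify $H^1(M;\R)$ with the space of real sums $\sum_{P\in K_*}y_PP$, by means of linking numbers. Our form has the class $y_0=\sum_k\partial F_k$. The binding orbits are mutually unlinked. So every class vanishes on the Seifert longitudes of $\partial M$ and on the orbits of $K_0$, and is represented by a form which vanishes near $K_0$. Adding a small form of this kind preserves the properties just obtained.

Hence for every rational class $y$ close to $y_0$ there is a function $\theta\colon M\to\R/\Z$, with $[d\theta]$ a positive multiple of $y$, which satisfies (i), (ii) and (iii). To make the $c_P$ distinct, add small bump functions which are constant near the orbits of $K_0$. The level curves in (ii) are Seifert longitudes because they are embedded and $d\theta$ vanishes on them.

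Near $P\in K_*$ the level sets are graphs $\vartheta=g(\tau,r)$, smooth up to $r=0$, so their closures in $S^3$ are immersed. Near $K_0$ they are described by (iii). Thus the components of the level sets form a transverse foliation with binding $K$, and Lemma~\ref{lem:euler} applies to all its leaves.

\emph{Step 4: self-linking numbers and genus.} The boundary of a regular level set of $\theta$ is a positive multiple of $y$. By Lemma~\ref{lem:euler}, $\sigma(y)\ge0$ for all rational $y$ near $y_0$. On the other hand, each $F_k$ has genus zero and one positive puncture, so $\sigma(y_0)=0$. A linear function with a local minimum is zero. Hence $\sigma$ vanishes on $K_*$.

Let $P\in K_0$, and consider the leaves of $\theta$ with an end at $P$. By (iii), they have no end at any other orbit of $K_0$. If such a leaf has $p'$ positive and $m'$ negative ends at $P$, Lemma~\ref{lem:euler} gives
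\[
(p'-m')\,\sigma(P)=2(g+p-1)\ge0 .
\]
The left-hand sides add up to $(2-2)\sigma(P)=0$, so all of them vanish, and $p=1$ for each of these leaves. A leaf whose only positive end is at $P$ has no negative end at $P$, by Stokes' theorem. For such a leaf the equation reads $\sigma(P)=0$.

So $\sigma$ vanishes on $K$, and Lemma~\ref{lem:euler} gives $g=0$ and $p=1$ for every leaf.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{main3}}
Assume that $\L$ is given by \eqref{eq:L}. By \cite[Proposition 6.1 and Lemma 6.8]{convex}, there are nondegenerate forms $\lambda_n=f_n\lambda\to\lambda$ with $f_n=1$ and $df_n=0$ along $\L$. The elements of $\L$ are then orbits of every $\lambda_n$. We may assume that they keep their indices. To see this, first multiply $\lambda$ by a function equal to $1+\varepsilon|z|^2$ near $\L$, where $\varepsilon$ is small and has the sign that moves the spectra of the asymptotic operators upwards. This makes the orbits nondegenerate without changing their indices, and a much smaller perturbation preserves both facts.

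Choose $J_n\in\J_{\rm reg}(\lambda_n)$ converging to $J$. Proposition~\ref{prop:nondeg} gives finite energy foliations $\tilde\F_n$ for $(\lambda_n,J_n)$, with a common energy bound and with bindings containing $\L$. They are regular by Proposition~\ref{prop:regular}(a). Their binding orbits have self-linking number $-1$ by Proposition~\ref{prop:smooth}. So by (R3), their non-trivial curves have winding one.

By Lemma~\ref{lem:system}, along a subsequence the limits of curves in $\tilde\F_n$ form a system $\G$. It is translation invariant and contains the cylinders over $\L$. Let $\tilde u\in\G$ be non-trivial. By (F2), $\pi\circ du$ has no zeros. So $\tilde u$ is an immersion, and it has winding one.

We claim that $\tilde u$ is embedded. An isolated intersection of two local branches of $\tilde u$ would give an intersection of $\tilde u$ with $\tilde u_c$ for small $c\neq0$, contradicting \eqref{eq:disjoint}. Hence $\tilde u$ is a finite covering of an embedded surface. For large $c$, the set $a^{-1}(c)$ is a single circle around $\infty$. The image of its tangent vector under $\pi\circ du$ winds once. This winding number is divisible by the degree of the covering, which proves the claim.

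Replace each trivial curve of $\G$ by the embedded cylinder with the same image. We obtain a finite energy foliation $\tilde\F$, with $\tilde\F_n\to\tilde\F$, whose non-trivial curves have winding one. Lemma~\ref{lem:fef} gives (i) and (ii), and Proposition~\ref{prop:regular}(b) gives (iii). \qed

\subsection{Proof of Theorem~\ref{main2}}
The foliation $\tilde\F$ just constructed is regular by Proposition~\ref{prop:regular}(b). Proposition~\ref{prop:smooth} then gives the transverse foliation and (i).

For (ii), the binding orbits of $\tilde\F_n$ can be taken to be low. Orbits in $K_0$ are hyperbolic with $\rho=1$, so they have index $2$. Let $P\in K_*$. We first show that a cover of $P$ is a limit of binding orbits of $\tilde\F_n$.

Take a regular leaf $F$ with an end at $P$, and regular leaves $F_n$ of $\tilde\F_n$ through a fixed point of $F$. Pass to a subsequence so that their closures converge to a set $Z$. By Lemma~\ref{lem:fef}(b), $Z$ lies in the union of $K$ and finitely many regular leaves. By Lemma~\ref{lem:ends}(b), every sufficiently small meridian $\gamma$ of $P$ meets $F$, and crosses all these leaves transversely, always with the same sign. By Lemma~\ref{lem:fef}(a), for large $n$ the leaf $F_n$ meets $\gamma$, and does so only with this sign. So $\partial F_n$ links with $\gamma$, and some binding orbit of $\tilde\F_n$ passes through the meridian disk.

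Letting $\gamma$ shrink, we find low orbits $P_n$ converging to a cover $P^m$. Thus $0\le m\rho(P)\le2$ and $\cz(P^m)\le3$. If $\rho(P)>1$, then $m=1$ and $\cz(P)=3$. If $0<\rho(P)<1$, then $\cz(P)=1$. If $\rho(P)=0$, then $P$ is degenerate, since otherwise $P^m$ and the $P_n$ would be hyperbolic of index $0$. \qed

\subsection{Proof of Theorem~\ref{main1} and Corollary~\ref{cor}}
All orbits of $\lambda$ have $\rho\ge1$, and those with $\rho=1$ have index $2$. So there are no resonant orbits. Let $\L$ be a standard unlink of orbits of index $2$ or $3$. We first show that the foliation of Theorem~\ref{main2} is weakly convex.

Here $K_0$ consists of orbits of index $2$, and $K_*$ of orbits of index $3$. By Proposition~\ref{prop:smooth}(ii), all ends on $K_*$ are positive. Each leaf has one positive end, and has ends on at most one orbit of $K_0$.

Let $P\in K_0$. A leaf with a positive end at $P$ could only have negative ends at $P$, which Stokes' theorem excludes. So the two positive half-sheets at $P$ belong to two planes. These form with $P$ a smooth embedded sphere $\S$. The two negative half-sheets lie on different sides of $\S$. Hence each belongs to a leaf with just one negative end, that is, to a cylinder with its positive end on $K_*$. All remaining leaves are planes asymptotic to $K_*$.

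If $K_0$ has $l$ elements, the spheres cut $S^3$ into $l+1$ components. Let $\U$ be one of them. Assign to each point of $\U\setminus K$ the positive limit of its leaf. This map is locally constant, because $\theta$ is a submersion near a compact path in the leaf from the point to $\partial M$. As $\U\setminus K$ is connected, $\U$ contains exactly one orbit of $K_*$.

The leaves in $\U$ correspond bijectively to the level curves of $\theta$ on the torus over this orbit, and these form a circle. If $\partial\U$ has $k\ge1$ components, exactly $k$ points of this circle correspond to cylinders. The $k$ complementary intervals are families of planes. A plane close to a cylinder follows it to its index-$2$ orbit. There it turns along a level set of $q_P$, and then follows one of the two planes bounded by that orbit. This is the breaking in Definition~\ref{def:wc}(iii). If $l=0$, then $d\theta(R)>0$ on the compact manifold $M$, so the leaves are global surfaces of section. Thus the foliation is weakly convex.

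In any weakly convex foliation, each binding orbit bounds a plane which is a leaf. So it is unknotted and unlinked with the other binding orbits, and its self-linking number is $-1$ by Lemma~\ref{lem:euler}. Thus the binding is admissible.

Conversely, let $\L$ be admissible, and let $P\in\L$. Applying the above to $\{P\}$, we see that $P$ bounds a disk transverse to the flow. The other orbits of $\L$ have linking number zero with $P$, so they miss this disk. Hence each component of $\L$ bounds a disk in the complement of the others. By the usual innermost circle argument these disks can be made disjoint. So $\L$ is a standard unlink, and (i) follows.

A binding is maximal, by \eqref{eq:obs}. By (i), a maximal $\L$ lies in a binding, and therefore equals it. This proves (ii).

The first statement of Corollary~\ref{cor} is (i) with $\L=\P_2(\lambda)$. For the second, take any weakly convex foliation. An orbit outside its binding meets infinitely many leaves, and hence a plane bounded by an orbit in $\P_3^{u,-1}(\lambda)$. By III, all index-$2$ orbits must be binding orbits. \qed

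\section{Proof of Proposition~\ref{prop:examples}}

Recall that the Hamiltonian flow on a star-shaped energy level in $\R^4$ is a reparametrized Reeb flow on $(S^3,\xi_0)$.

\subsection{A convex example}
Let $V$ be a smooth even function with $0\le V''\le1$ which vanishes exactly on $[-1,1]$. For $\omega>\max\{k,2\}$, consider
\[
H=\tfrac12p^2+V(q)+\tfrac\omega2(x^2+y^2).
\]
The level $H=1$ bounds a convex domain containing the origin. It carries the orbits $Q_c=\{q=c,\ p=0\}$, for $|c|\le1$. They bound the disjoint disks $\{q=c,\ p\ge0\}$, so they are mutually unlinked.

The rotation number of an orbit is half the mean index of the linearized flow in $\R^4$. So it is the sum of the rotation numbers of the linearized flows in the $(x,y)$-plane and in the $(q,p)$-plane. Both are non-negative, by convexity. For $Q_c$ they are $1$ and $0$. The transverse linearized flow of $Q_c$ is the shear generated by $\frac12p^2$. So the eigenvalues of $A_{Q_c}$ with winding $1$ are $0$ and a negative number, and $\cz(Q_c)=2$. The covers of $Q_c$ have larger index.

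Along any other periodic orbit, $(q,p)$ turns around the origin with angular speed $(p^2+qV'(q))/(p^2+q^2)\le1$. Its period is therefore at least $2\pi$. Hence $\rho\ge\omega$, and $\cz\ge2\omega-1>\max\{k,2\}$. In particular the form is weakly convex. A binding with indices at most $k$ would consist of finitely many $Q_c$. Any further $Q_c$ would then contradict \eqref{eq:obs}. This proves (i).

\subsection{A toric example}
Consider the hypersurface on which $(|z_1|^2,|z_2|^2)$ lies on a smoothing of the staircase with vertices $(0,2)$, $(1,2)$, $(1,1)$, $(2,1)$, $(2,0)$. It is star-shaped. It is the union of invariant sets $T_s$, $s\in[0,1]$, where $T_0=\{z_1=0\}$ and $T_1=\{z_2=0\}$ are circles and the others are tori. Say that an orbit has type $(m,n)$ if it winds $m$ times in $\arg z_1$ and $n$ times in $\arg z_2$. If $s<s'$, orbits on $T_s$ and $T_{s'}$ of types $(m,n)$ and $(m',n')$ have linking number $nm'$.

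There are $0<s_1<s_2<1$ such that $T_{s_1}$ is foliated by mutually unlinked orbits of type $(1,0)$, and $T_{s_2}$ by mutually unlinked orbits of type $(0,1)$. Take any transverse foliation. Applying \eqref{eq:obs} to a non-binding orbit in $T_{s_1}$ gives a binding orbit on some $T_s$, with $s<s_1$ and $n\ne0$. In the same way, $T_{s_2}$ gives a binding orbit on some $T_{s'}$, with $s'>s_2$ and $m'\neq0$. These two binding orbits are linked. This proves (ii). \qed

\end{document}
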